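\documentclass[a4paper,12pt]{article}
\usepackage[parfill]{parskip}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newlist{steps}{enumerate}{1}
\setlist[steps]{label=\arabic*),leftmargin=0pt,itemindent=*}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sc}{\mathbb{S}^1}
\newcommand{\Hom}{\mathrm{Homeo}_+}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\SO}{\mathrm{SO}(2,\mathbb{R})}
\newcommand{\Aff}{\mathrm{L}_2}
\newcommand{\Int}{\operatorname{int}}

\begin{document}

\title{Closed transitive groups of homeomorphisms of\\ the circle and the line}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the closed groups of orientation-preserving homeomorphisms of the circle and of the line that have no countable orbit. Each is transitive, and is a Lie group of dimension at most 3, the full group, or a covering group of $\Hom(\Sc)$. This answers a question of Ghys on closed transitive groups, which Giblin and Markovic had answered for groups containing a non-constant path.
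\end{abstract}

\section{Introduction}

The connected locally compact groups that act transitively on a 1-manifold have been known since Brouwer \cite{brouwer}. On the circle they are the rotation group and the finite covering groups of $\PSL(2,\R)$. On the line there are three of them (cf.\ Theorem \ref{brouwer}). This list is a basic tool in topological geometry, cf.\ \cite{salzmann}.

Ghys \cite[Problem 4.4]{ghys} asked what happens when both connectedness and local compactness are dropped. Is every closed transitive subgroup of $\Hom(\Sc)$ conjugate to a group on Brouwer's list, to $\Hom(\Sc)$ itself, or to one of its finite covering groups?

Giblin and Markovic \cite{gm} proved this for groups that contain a non-constant continuous path. Their proof moves tuples of points along paths in the group, so it does not apply to a group that might be totally disconnected. In another direction, Bonatti, Carnevale and Triestino \cite{bct} treated groups that are not locally discrete and whose non-trivial elements have a bounded number of fixed points. To our knowledge, the question has otherwise remained open. We answer it affirmatively. We also weaken transitivity to the absence of countable orbits, and we treat the line as well as the circle.

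The proof shares its use of Brouwer's Theorem with, and in outline resembles, the work of Creutz, Ho and Steinke \cite{chs} on toroidal circle planes. They examine a group by adding one point at a time. At each step the stabiliser either moves the next point through an interval or fixes a further point. The process stops because three points are rigid, and Brouwer's Theorem then identifies the group. In their setting the alternative comes from connectedness, and the rigidity comes from the circles of the plane. We have neither, which leaves two tasks.

(A) Prove a version of the alternative that does not use connectedness.

(B) When the process stops, extract an invariant geometry that is rigid enough to make the group locally compact.

For (A) we study closed sets of tuples that are invariant under elements near the identity. At the first length where such a set occurs, we show that one of them is the graph of a continuous function, strictly monotone in each variable. This graph is the geometry needed for (B).

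Throughout, $M$ is $\R$ or $\Sc=\R/\mathbb{Z}$, and $\Hom(M)$ carries the compact-open topology. Finite sets count as countable. We write
$$\Aff=\{x\mapsto ax+b \mid a>0,\ b\in\R\}.$$
After the preliminaries in Section 2, we carry out (A) and (B) in Section 3 and obtain our first theorem.

\begin{theorem}\label{primitive}
Let $G$ be a closed subgroup of $\Hom(M)$ with no countable orbit. Assume that the identity is the only homeomorphism of $M$ that commutes with an open subgroup of $G$. Then exactly one of the following occurs.
\begin{enumerate}
\item $G=\Hom(M)$.
\item $M=\Sc$ and $G$ is conjugate to $\PSL(2,\R)$.
\item $M=\R$ and $G$ is conjugate to $\Aff$.
\end{enumerate}
\end{theorem}

For a subgroup $H$ of $\Hom(\Sc)$, let $H^{(n)}$ be the group of all lifts of its elements to the $n$-fold covering circle, and let $\widetilde H$ be the group of all lifts to $\R$. In Section 4 we remove the assumption on commuting homeomorphisms.

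\begin{theorem}\label{full}
Let $G$ be a closed subgroup of $\Hom(M)$ with no countable orbit. Then $G$ is transitive and, up to conjugacy, exactly one of the following occurs.
\begin{enumerate}
\item $M=\Sc$ and $G=\SO$.
\item $M=\Sc$ and $G=\PSL(2,\R)^{(n)}$ for some $n\ge1$.
\item $M=\Sc$ and $G=\Hom(\Sc)^{(n)}$ for some $n\ge1$.
\item $M=\R$ and $G=\{x\mapsto ax+b\mid a\in\Lambda,\ b\in\R\}$, where $\Lambda$ is a closed subgroup of the multiplicative group of positive reals.
\item $M=\R$ and $G$ is $\widetilde{\PSL(2,\R)}$ or $\widetilde{\Hom(\Sc)}$.
\item $M=\R$ and $G=\Hom(\R)$.
\end{enumerate}
\end{theorem}

\begin{remark}
A transitive group has no countable orbit, so Cases 1 to 3 answer Ghys's question. The hypothesis cannot be weakened to minimality of the action, as cocompact Fuchsian groups show. We do not classify the minimal groups that have a countable orbit, but Corollary \ref{minimal} describes their topology. Case 4 with $\Lambda$ infinite cyclic shows that a closed transitive group on the line need not be connected.
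\end{remark}

\section{Preliminaries}

From here until the end of the proof of Theorem \ref{full}, $G$ is a closed subgroup of $\Hom(M)$ with no countable orbit. It acts diagonally on $M^k$. The letter $W$ denotes a symmetric neighbourhood of the identity in $G$, which we may shrink finitely often in the course of an argument.

\subsection{Boxes, stable sets and equivariant maps}

An \textit{interval} is a non-empty connected open subset of $M$ whose closure is a compact arc. It is linearly ordered by the orientation. Given an interval $I$ and a small enough $W$, we have $g[x,y]=[gx,gy]\subseteq I$ whenever $g\in W$, $x<y$ and $x,y,gx,gy\in I$.

A \textit{$k$-box} is a product of $k$ intervals with pairwise disjoint closures. A $0$-box is a point. If $x$ is a coordinate of a box, an \textit{$x$-line} is a subset on which $x$ runs through its interval and the other coordinates are constant. An \textit{$x$-segment} is a non-degenerate compact arc in an $x$-line.

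A subset $E$ of a box $O$ is \textit{stable} if it is closed in $O$ and there is a $W$ such that
$$p\in E\iff gp\in E\qquad\text{whenever } g\in W \text{ and } p,gp\in O.$$
Since $W$ is symmetric, it is enough to check one implication. The restriction of a stable set to a smaller box is stable, and so is its boundary in $O$. We call $E$ \textit{trivial} if $E=\emptyset$ or $E=O$. The group $G$ is \textit{$k$-flexible} if every stable subset of every $k$-box is trivial.

A continuous map $\varphi$ from a box $B$ to $M$ is \textit{equivariant} if there is a $W$ such that $\varphi(gb)=g\varphi(b)$ whenever $g\in W$ and $b,gb\in B$. In that case $h\varphi h^{-1}$ is equivariant on $hB$ for every $h\in G$.

\begin{lemma}\label{one}
$G$ is $1$-flexible, and every open subgroup of $G$ acts minimally on $M$.
\end{lemma}
\begin{proof}
Suppose that $E$ is a non-trivial stable subset of an interval $I$. Some component of $I\setminus E$ has an endpoint $x\in E$, say its left endpoint. Fix $z$ in that component. If $g$ is close to the identity, then $gx\in I$ and $gz$ lies in the same component. By stability, $gx$ is the last point of $E$ before $gz$, so $gx=x$. Thus the stabiliser $G_x$ is open. As $G$ is second countable, $G_x$ has countable index. Hence $x$ has a countable orbit, a contradiction.

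A closed set that is invariant under an open subgroup meets every interval in a stable set. It is therefore open, and so equals $\emptyset$ or $M$.
\end{proof}

\begin{lemma}\label{flex}
Assume that $G$ is $k$-flexible.

(a) Two equivariant maps on a $k$-box that agree at one point are equal.

(b) Let $\Omega$ be a connected open set of $k$-tuples of distinct points, let $p\in\Omega$, and fix $W$. Consider the points $g_m\cdots g_1p$, where $g_i\in W$ and $g_i\cdots g_1p\in\Omega$ for all $i$. These points are dense in $\Omega$.

(c) A stable subset of a $(k+1)$-box that is a union of $x$-lines, for some coordinate $x$, is trivial.
\end{lemma}
\begin{proof}
In (a), the set where the maps agree is stable. In (b), the closure of the set of these points meets every box in $\Omega$ in a stable set, so it is open and closed in $\Omega$. In (c), write the set as $E_0\times I$. Fix $z\in I$ and take $W$ with $Wz\subseteq I$. This shows that $E_0$ is stable.
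\end{proof}

The set in (b) is a local orbit in the sense of Hjorth \cite{hjorth}.

Let $C(G)$ be the group of all homeomorphisms of $M$ that commute with some open subgroup of $G$. It is normalised by $G$. It acts freely on $M$, because the fixed point set of each of its elements is closed and invariant under an open subgroup.

\subsection{Some results on transformation groups}

\begin{theorem}[Brouwer, cf.\ {\cite[96.29, 96.30]{salzmann}}]\label{brouwer}
A connected group of homeomorphisms of $M$ without a global fixed point is transitive. If it is also locally compact, then it is conjugate to one of the following groups.

(a) $\SO$ or $\PSL(2,\R)^{(n)}$, when $M=\Sc$.

(b) The translation group, $\Aff$ or $\widetilde{\PSL(2,\R)}$, when $M=\R$.
\end{theorem}

\begin{theorem}[H\"older, cf.\ {\cite[Section 6]{ghys}} and {\cite[Chapter 2]{navas}}]\label{holder}
A group of homeomorphisms that acts freely on $\R$ is abelian. If it is not cyclic, then it has exactly one minimal set. If moreover this set is $\R$, then the group is conjugate to a dense group of translations.
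\end{theorem}

\begin{lemma}\label{normaliser}
The normaliser of the translation group in $\Hom(\R)$ is $\Aff$. The groups $\Aff$ and $\PSL(2,\R)$ are their own normalisers in $\Hom(\R)$ and $\Hom(\Sc)$, respectively.
\end{lemma}
\begin{proof}
If $f$ normalises the translations, then $f(x+t)=f(x)+\alpha(t)$ with $\alpha$ additive and increasing, so $f\in\Aff$. The translations form the commutator subgroup of $\Aff$. Finally, $\PSL(2,\R)$ is transitive with point stabiliser $\Aff$. The last two facts reduce the remaining claims to the first.
\end{proof}

We also use the following standard facts. The group $G$ is Polish, and a sequence in $G$ converges to $g\in G$ as soon as it does so pointwise. A sequence $(g_n)$ converges if both $g_m^{-1}g_n$ and $g_mg_n^{-1}$ tend to the identity as $m,n\to\infty$. A closed subgroup of countable index is open, by Baire's theorem. A totally disconnected locally compact group has arbitrarily small open subgroups, by van Dantzig's theorem.

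\section{Proof of Theorem \ref{primitive}}

Lemmas \ref{shadow} to \ref{graph} show that the first failure of flexibility produces an equivariant map that is strictly monotone in each variable. A map in one variable gives an element of $C(G)$, by Lemma \ref{two}. A map in several variables makes $G$ locally compact, by Lemmas \ref{equi} and \ref{lc}. We then apply Brouwer's Theorem.

A subset of a box is \textit{increasing in $x$} if it is closed under increasing the coordinate $x$ within its interval. \textit{Decreasing} is defined likewise, and \textit{monotone in $x$} means one or the other. For a subset $E$ of a box $B\times I$, a point $a\in I$ is a \textit{wall} if it lies in an interval $J\subseteq I$ with $E\cap(B\times J)=\emptyset$.

\begin{lemma}\label{shadow}
Let $E$ be a stable subset of a box $B\times I$.

(a) If $a$ is a wall, then the \emph{shadow}
$$\{(b,y)\in B\times I\mid (b,z)\in E\text{ for some } z \text{ with } a\le z\le y\}$$
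is stable. So is the shadow defined by $y\le z\le a$.

(b) If $a<a'$ are walls, then $\{b\in B\mid (b,z)\in E\text{ for some }z\in[a,a']\}$ is stable in $B$.
\end{lemma}
\begin{proof}
The sets are closed because $z$ ranges over a compact arc. Let $J$ be the interval belonging to the wall $a$, and take $W$ with $Wa\subseteq J$. Suppose that $g\in W$, $(b,z)\in E$, $a\le z\le y$ and $g(b,y)\in B\times I$. Then $ga\le gz\le gy$ in $I$, so $(gb,gz)\in E$. Hence $gz\notin J$, and therefore $gz\ge a$. This proves (a). The same argument at both ends proves (b).
\end{proof}

\begin{lemma}\label{monotone}
Let $k\ge2$ and assume that $G$ is $(k-1)$-flexible. Let $E$ be a non-trivial stable subset of a $k$-box, and let $x$ be a coordinate. Then the restriction of $E$ to some smaller box has a non-trivial shadow in the direction of $x$. This shadow is monotone in $x$ and in every coordinate in which $E$ is monotone.
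\end{lemma}
\begin{proof}
Write the box as $B\times I$ with $x\in I$. By Lemma \ref{flex}(c), there are points $(b,a)\notin E$ and $(b,z)\in E$ on the same $x$-line. Shrink $B$ about $b$ so that $a$ is a wall, and take the shadow on the side of $z$. It contains $(b,z)$ and misses $(b,a)$. The statement on monotonicity follows from the definition of a shadow.
\end{proof}

The next lemma is the main step. It excludes stable sets that look like a comb with a Cantor set of teeth.

\begin{lemma}\label{comb}
Let $k\ge2$ and assume that $G$ is $(k-1)$-flexible. If a non-empty stable subset $E$ of a $k$-box is monotone in at least one coordinate, then $E$ has non-empty interior.
\end{lemma}
\begin{proof}
We use downward induction on the number $m$ of coordinates in which $E$ is monotone. The case $m=k$ is clear. Let $1\le m<k$, and suppose that $E$ is nowhere dense.

Write the box as $U\times I\times J$ with points $(u,x,y)$, where $E$ is monotone in $y$ but not in $x$. By symmetry we may assume that $E$ is increasing in $y$. Let $\pi$ be the projection to the $(k-2)$-box $U$. When $k=2$, a meagre subset of $U$ is an empty one.

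\begin{steps}
\item We show that $\pi(E)$ is not meagre. Lemma \ref{monotone} gives a non-empty shadow in the direction of $x$ that is monotone in at least $m+1$ coordinates. By induction it has interior points. Its image under $\pi$ is contained in $\pi(E)$.

\item Call $u\in U$ \textit{generic} if the slice $\{(x,y)\mid (u,x,y)\in E\}$ is nowhere dense in $I\times J$. For each open rectangle $R\subseteq I\times J$, the set $\{u\mid \{u\}\times R\subseteq E\}$ is closed and nowhere dense. Letting $R$ run through a countable base, we see that the non-generic points form a meagre set.

\item We show that if $u$ is generic and $(u,x,y)\in E$, then $E$ contains the whole $y$-line through this point. Fix $y_1\in J$ with $y_1>y$, and let $J_1=\{y'\in J\mid y'<y_1\}$. The set $\{x'\mid (u,x',y_1)\in E\}$ has no interior, since $u$ is generic and $E$ is increasing in $y$. So there are $a<x<a'$, arbitrarily close to $x$, with $(u,a,y_1)\notin E$ and $(u,a',y_1)\notin E$.

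Since $E$ is closed and increasing in $y$, both $a$ and $a'$ are walls over $U'\times J_1$, for a small box $U'$ about $u$. The stable subset of $U'\times J_1$ given by Lemma \ref{shadow}(b) contains $(u,y)$. By flexibility it is all of $U'\times J_1$. Thus for each $y'\in J_1$ there is an $x'\in[a,a']$ with $(u,x',y')\in E$. Letting $a$ and $a'$ tend to $x$, we get $(u,x,y')\in E$. The remaining values of $y'$ are covered by monotonicity.

\item Let $E_*$ be the set of all $p\in E$ such that $\pi(E\cap N)$ is non-meagre for every neighbourhood $N$ of $p$. This set is closed. It is stable, since its definition is local and $\pi$ commutes with the action of $G$. It is non-empty by part 1), since the box has a countable base.

Let $(u,x,y)\in E_*$, and let $U'\times I'\times J'$ be a box about $(u,x,y')$, where $y'\in J$ is arbitrary. By part 3), the set $\pi(E\cap(U'\times I'\times J'))$ contains every generic point of $\pi(E\cap(U'\times I'\times J))$. By part 2) it is therefore non-meagre, and so $(u,x,y')\in E_*$. Hence $E_*$ is a non-empty, nowhere dense, stable union of $y$-lines. This contradicts Lemma \ref{flex}(c). \qedhere
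\end{steps}
\end{proof}

\begin{lemma}\label{graph}
Let $k\ge2$. Assume that $G$ is $(k-1)$-flexible but not $k$-flexible. Then there is a box $I_1\times\dots\times I_k$ with the following property. For each $j$, there is an equivariant map from a box contained in $\prod_{i\ne j}I_i$ into $I_j$ that is strictly monotone in each variable.
\end{lemma}
\begin{proof}
Applying Lemma \ref{monotone} to each coordinate in turn, we obtain a non-trivial stable subset $K$ of a $k$-box that is monotone in every coordinate. We reverse the order on some of the intervals so that $K$ is increasing in every coordinate. Then $\Int K$ is increasing in every coordinate as well.

The boundary $\Sigma=K\setminus\Int K$ is non-empty, stable and nowhere dense. Along any coordinate line, the points outside $K$ come first, then those of $\Sigma$, and then those of $\Int K$.

Call a sub-box $B\times I$, with $x\in I$, \textit{$x$-bounded} if there are $a<a'$ in $I$ such that $B\times\{a\}$ misses $K$ and $B\times\{a'\}\subseteq\Int K$. In such a box, $\Sigma$ meets every $x$-line and lies in $B\times[a,a']$. If a coordinate line in the direction of $x$ has a point outside $K$ and a point in $\Int K$, then every sufficiently thin box about this line is $x$-bounded.

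\begin{steps}
\item We show that an $x$-bounded box exists for some coordinate $x$. Choose a subset of $\Sigma$ that is a product of $m$ intervals and $k-m$ points, with $m\ge0$ maximal. Then $m<k$. Write this subset as $Q\times\{c\}$, where $c$ is the value of a constant coordinate $x$.

By maximality there are $q_0\in Q$ and $a<c$ with $(q_0,a)\notin\Sigma$. The same holds for all $q$ in a neighbourhood of $q_0$ in $Q$. By maximality again, there is such a $q$ and an $a'>c$ with $(q,a')\notin\Sigma$. Then $(q,a)\notin K$ and $(q,a')\in\Int K$, as required.

\item We show that, in an $x$-bounded box, $\Sigma$ contains no $y$-segment for any other coordinate $y$. Write the box as $U\times I\times J$ with points $(u,x,y)$, and suppose that $\Sigma$ contains a $y$-segment. In the $y$-range of this segment choose intervals $J_0<J_1$ with disjoint closures. Consider the subset
$$F=\{(u,y,y')\mid \{(u,x)\}\times[y,y']\subseteq\Sigma\text{ for some }x\}$$
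of the $k$-box $U\times J_0\times J_1$. Since $x$ is confined to $[a,a']$, the set $F$ is closed. It is stable, as we see by taking $W$ with $W[a,a']\subseteq I$. It is also non-empty and increasing in $y$.

By Lemma \ref{comb}, $F$ has interior points. So there are a box $U'\subseteq U$ and points $y_0<y_1$ such that, for every $u\in U'$,
$$\{(u,\chi(u))\}\times[y_0,y_1]\subseteq\Sigma\qquad\text{for some }\chi(u)\in I.$$

\item We continue the argument of part 2). For $y_0<t<y_1$, let $D_t$ be the interior of $\{(u,x)\in U'\times I\mid(u,x,t)\in K\}$. If $(u,x)\in D_t$, then $(u,x,y_1)\in\Int K$. This forces $x>\chi(u)$, and so $(u,x,s)\in K$ for every $s\ge y_0$. Hence $D_t\subseteq D_s$ for all $s,t\in(y_0,y_1)$. Thus $D=D_t$ does not depend on $t$.

Fix $t$ and take $W$ with $Wt\subseteq(y_0,y_1)$. If $g\in W$ and both $(u,x)$ and $g(u,x)$ lie in $U'\times I$, then $(u,x)\in D_t$ if and only if $g(u,x)\in D_{gt}$. So the complement of $D$ is a stable subset of the $(k-1)$-box $U'\times I$. It contains $U'\times\{a\}$ and misses every point with $x>a'$. This contradicts flexibility and proves the claim of part 2).

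\item Take an $x$-bounded box, a point $p$ of $\Sigma$ in it, and a coordinate $y\ne x$. By part 2), the $y$-line through $p$ meets $\Sigma$ only in $p$. Hence $p$ lies in a smaller box $I_1\times\dots\times I_k$ that is $y$-bounded. By part 2) again, this box contains no $x$-segment of $\Sigma$ either. So each of its coordinate lines meets $\Sigma$ at most once.

For each $j$, it follows that $p$ lies in a sub-box $B\times I_j$ that is bounded in the $j$th coordinate. There $\Sigma$ is the graph of a map $\varphi$ from $B$ to a compact arc in $I_j$. The graph is closed, so $\varphi$ is continuous. It is injective in each variable, hence strictly monotone in each variable. It is equivariant because $\Sigma$ is stable and a small $W$ maps the compact arc into $I_j$. \qedhere
\end{steps}
\end{proof}

We first apply this with $k=2$.

\begin{lemma}\label{two}
If $G$ is not $2$-flexible, then $C(G)$ is non-trivial.
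\end{lemma}
\begin{proof}
By Lemmas \ref{one} and \ref{graph}, there is an injective equivariant map $\varphi$ from an interval $I$ into an interval disjoint from $I$.

\begin{steps}
\item Let $M=\R$. Call a map from a connected open subset of $\R$ to $\R$ \textit{central} if every point of its domain lies in an interval on which the map is injective and equivariant. Such a map is strictly monotone. By Lemma \ref{flex}(a), two central maps that agree at one point agree on the intersection of their domains. Hence $\varphi$ has a largest central extension $\psi:J\to\R$.

Fix $x\in I$. Take $W$ as in the definition of equivariance for $\varphi$, with $Wx\subseteq I$. For $g\in W$, the central map $g\psi g^{-1}$ on $gJ$ agrees with $\psi$ at $gx$. By maximality, $gJ\subseteq J$ and $g\psi g^{-1}=\psi$ on $gJ$. So the open subgroup generated by $W$ preserves $J$ and $\psi(J)$ and commutes with $\psi$. Lemma \ref{one} gives $J=\psi(J)=\R$. Thus $\psi\in C(G)$, and $\psi$ is not the identity.

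\item Let $M=\Sc$. The group $\widetilde G$ is closed and has no countable orbit, and a lift of $\varphi$ is equivariant for it. By part 1), this lift extends to some $\psi\in C(\widetilde G)$. The group $C(\widetilde G)$ contains the deck transformations and is abelian by Theorem \ref{holder}. So $\psi$ induces an element of $C(G)$ that extends $\varphi$. \qedhere
\end{steps}
\end{proof}

In the next two lemmas we assume that $G$ is $2$-flexible and $r$-flexible, but not $(r+1)$-flexible, where $r\ge2$.

\begin{lemma}\label{equi}
For every compact subset of $M$, some $W$ is equicontinuous on that subset.
\end{lemma}
\begin{proof}
Let $\varphi:I_1\times\dots\times I_r\to I$ be a map given by Lemma \ref{graph}. Choose non-degenerate compact arcs $C_i\subseteq I_i$. Choose $\varepsilon>0$ such that each $C_i$ has length greater than $4\varepsilon$ and its closed $\varepsilon$-neighbourhood lies in $I_i$. We also require that the closed $\varepsilon$-neighbourhood of $I$ lies in an interval. Take $W$ as in the definition of equivariance, so small that its elements move the points of $I$ and of all $C_i$ by less than $\varepsilon$.

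\begin{steps}
\item We show that there are no $\alpha<\alpha'$ in $C_1$ and $h_n\in W$ such that the length of $h_n[\alpha,\alpha']$ tends to $0$. Suppose otherwise. By Helly's selection theorem, we may assume that $h_n$ converges pointwise on $I$ and on all $C_i$ to a map $\rho$, which is weakly increasing on each of them. Then $\rho\alpha=\rho\alpha'$. By equivariance and continuity of $\varphi$,
\begin{equation}\label{rho}
\rho\,\varphi(x_1,\dots,x_r)=\varphi(\rho x_1,\dots,\rho x_r)\qquad\text{for all } x_i\in C_i.
\end{equation}
Fix $x_3,\dots,x_r$ and a point $\alpha''\in(\alpha,\alpha')$, and put $f(s,t)=\varphi(s,t,x_3,\dots,x_r)$.

For every $t\in C_2$, equation \eqref{rho} gives $\rho f(\alpha,t)=\rho f(\alpha',t)$. The point $f(\alpha'',t)$ lies strictly between $f(\alpha,t)$ and $f(\alpha',t)$, so $\rho$ is constant near it. Hence $t\mapsto\rho f(\alpha'',t)$ is locally constant, and therefore constant on $C_2$. Since $\varphi$ is injective in its second variable, \eqref{rho} shows that $\rho$ is constant on $C_2$. This is impossible, because $\rho$ moves points by at most $\varepsilon$.

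\item Let $A$ be the interval of all points of $C_1$ at distance more than $2\varepsilon$ from its ends. Suppose that $W$ is not equicontinuous at some $x\in A$. Then there are arcs $A_n$ shrinking to $x$ and $g_n\in W$ such that the lengths of the arcs $g_nA_n\subseteq C_1$ are bounded away from $0$. A subsequence of these arcs has a non-degenerate arc in common. This contradicts part 1) with $h_n=g_n^{-1}$.

\item For $h\in G$, the neighbourhood $hWh^{-1}$ is equicontinuous at every point of $hA$. By minimality, finitely many of the intervals $hA$ cover the given compact set. We intersect the corresponding neighbourhoods. \qedhere
\end{steps}
\end{proof}

\begin{lemma}\label{lc}
$G$ is locally compact.
\end{lemma}
\begin{proof}
If $M=\Sc$, some symmetric $W$ is equicontinuous on all of $M$. We apply the Arzel\`a--Ascoli theorem to a sequence in $W$ and to the sequence of its inverses. Since $G$ is closed, this shows that $W$ is relatively compact in $G$.

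Let $M=\R$. The neighbourhood in Lemma \ref{equi} depends on the compact set, so we need a further argument. By Lemma \ref{graph}, there is an equivariant map $\varphi$ on a box $B=I_1\times\dots\times I_r$, strictly monotone in each variable, whose image lies to the right of a compact arc $C=[c,c']$ containing all $I_i$. The image $\varphi(B)$ is an interval. Fix $b_0\in B$. Take $W$ as in the definition of equivariance, with $Wb_0\subseteq B$.

Call a sequence $(h_n)$ in $G$ \textit{good} if $h_n\to\mathrm{id}$ on $C$ and $h_n\varphi(b_0)=\varphi(h_nb_0)$ for large $n$. Here and below, convergence on a set is pointwise.

\begin{steps}
\item Let $(h_n)$ be good. For large $n$, the equivariant maps $\varphi$ and $h_n\varphi h_n^{-1}$ agree at the point $h_nb_0$ of the box $B\cap h_nB$. By Lemma \ref{flex}(a),
\begin{equation}\label{good}
h_n\varphi(b)=\varphi(h_nb)\qquad\text{whenever } b,h_nb\in B.
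\end{equation}
In particular, $h_n\to\mathrm{id}$ on $\varphi(B)$.

\item Let $(h_n)$ be good, let $g\in W$, and assume that $gh_ng^{-1}\to\mathrm{id}$ on $C$. We show that $(gh_ng^{-1})$ is good. For large $n$, the points $g^{-1}b_0$, $h_ng^{-1}b_0$ and $gh_ng^{-1}b_0$ all lie in $B$. So equivariance and \eqref{good} give
$$gh_ng^{-1}\varphi(b_0)=gh_n\varphi(g^{-1}b_0)=g\varphi(h_ng^{-1}b_0)=\varphi(gh_ng^{-1}b_0).$$

\item Let $h_n\in W$ tend to the identity on an interval containing $C$, and let $w<c$ be a point of that interval. Then $(h_n)$ is good. We show that $h_n\to\mathrm{id}$ on $[w,\infty)$. Suppose otherwise, and let $x>c'$ be the largest real number such that $h_n\to\mathrm{id}$ on $[w,x)$.

We apply Lemma \ref{flex}(b) to the pair $(w,x)$ and to $\Omega=\{(s,t)\mid s<c,\ t>c'\}$. It gives products $u_i=g_i\cdots g_1$ of elements of $W$, for $1\le i\le m$, such that $(u_iw,u_ix)\in\Omega$ for all $i$ and $u_mx\in\varphi(B)$. For each $i$, the sequence $(u_ih_nu_i^{-1})$ tends to the identity on $[u_iw,u_ix)$, which contains $C$.

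By part 2) and induction on $i$, all these sequences are good. By part 1), the last one tends to the identity near $u_mx$. Hence $h_n\to\mathrm{id}$ near $x$, contrary to the choice of $x$.

\item Lemma \ref{graph} also gives a map whose image lies to the left of its variables, and the same argument applies to that map. So there are a neighbourhood $W_0$ and an interval $A$ with the following property. Every sequence in $W_0$ that tends to the identity on $A$ tends to the identity in $G$.

Let $C'$ be a compact arc with $\overline A$ in its interior. By Lemma \ref{equi}, we can choose a symmetric neighbourhood $W_1$ that is equicontinuous on $C'$, with $W_1\overline A\subseteq C'$ and $W_1^2\subseteq W_0$. Every sequence in $W_1$ has a subsequence $(g_n)$ such that $g_n$ and $g_n^{-1}$ converge on $A$.

By equicontinuity, $g_m^{-1}g_n$ and $g_mg_n^{-1}$ tend to the identity on $A$ as $m,n\to\infty$. They lie in $W_0$, so they tend to the identity in $G$. Hence $(g_n)$ converges in $G$, and $W_1$ is relatively compact. \qedhere
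\end{steps}
\end{proof}

We now identify the group.

\begin{lemma}\label{identify}
If $C(G)$ is trivial, then $G=\Hom(M)$ or $G$ is conjugate to $\PSL(2,\R)$ or $\Aff$.
\end{lemma}
\begin{proof}
Assume first that $G$ is $k$-flexible for every $k$. The space of increasing $k$-tuples in $\R$ is connected, and so is the space of positively cyclically ordered $k$-tuples in $\Sc$. By Lemma \ref{flex}(b), every orbit of $G$ in this space is dense. So every element of $\Hom(M)$ can be approximated on any finite set by elements of $G$. By monotonicity, $G$ is dense in $\Hom(M)$. As $G$ is closed, $G=\Hom(M)$.

Otherwise, let $r+1$ be the least length at which flexibility fails. Lemmas \ref{one} and \ref{two} give $r\ge2$, so $G$ is locally compact by Lemma \ref{lc}. Its identity component $G^1$ is non-trivial. For if not, van Dantzig's theorem would give an open subgroup with an orbit inside a small interval, contrary to Lemma \ref{one}. The fixed point set of $G^1$ is closed and $G$-invariant, hence empty. Thus $G^1$ is on the list in Theorem \ref{brouwer}.

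We rule out the groups on this list that have a non-trivial centre.
\begin{itemize}
\item If $G^1$ is $\SO$, or $\PSL(2,\R)^{(n)}$ with $n\ge2$, then its centre consists of rotations. Conjugation by $G$ preserves the centre and preserves rotation numbers. So the centre lies in $C(G)$.
\item If $G^1=\widetilde{\PSL(2,\R)}$, then conjugation by $G$ fixes the generator of the centre that moves points to the right. This generator lies in $C(G)$.
\item If $G^1$ is the translation group, then $G$ is a closed subgroup of $\Aff$ by Lemma \ref{normaliser}. So $G^1$ is open in $G$ and lies in $C(G)$.
\end{itemize}
Hence $G^1$ is conjugate to $\PSL(2,\R)$ or $\Aff$, and $G=G^1$ by Lemma \ref{normaliser}.
\end{proof}

This proves Theorem \ref{primitive}.

\section{Proof of Theorem \ref{full}}

We treat the line in Lemma \ref{line} and deduce the result for the circle in Lemma \ref{circle}. Dividing by a centraliser, as in Case 3 below, is a standard device, cf.\ \cite{ghys} and \cite{gm}.

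\begin{lemma}\label{line}
If $M=\R$, then $G$ is conjugate to a group in Case 4, 5 or 6 of Theorem \ref{full}.
\end{lemma}
\begin{proof}
The group $C(G)$ acts freely on $\R$. We distinguish three cases.

\begin{enumerate}[label=Case \arabic*:,leftmargin=0pt,itemindent=*]
\item $C(G)$ is trivial. By Theorem \ref{primitive}, $G$ is $\Hom(\R)$ or a conjugate of $\Aff$.

\item $C(G)$ is not cyclic. Its unique minimal set is $G$-invariant, and so equals $\R$. By Theorem \ref{holder}, we may assume that $C(G)$ is a dense group of translations. Then $G$ normalises the full translation group, and $G\le\Aff$ by Lemma \ref{normaliser}.

Some open subgroup of $G$ commutes with a non-trivial translation, and therefore consists of translations. This subgroup is closed and acts minimally, so it contains all translations. Hence $G$ is as in Case 4 of the theorem.

\item $C(G)$ is infinite cyclic. We may assume that it is generated by $T:x\mapsto x+1$. As $G$ preserves the orientation and normalises $\langle T\rangle$, it commutes with $T$. The closure of $G\langle T\rangle$ is therefore $\widetilde H$ for a closed subgroup $H$ of $\Hom(\Sc)$. This group $H$ has no countable orbit.

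We show that $C(H)$ is trivial. Let $z$ be a lift of an element of $C(H)$. For $g\in G$ near the identity, $zgz^{-1}g^{-1}$ is a deck transformation that depends continuously on $g$. So it is the identity for all $g$ in some $W$. Hence $z\in C(G)=\langle T\rangle$.

By Theorem \ref{primitive}, we may now assume that $H$ is $\PSL(2,\R)$ or $\Hom(\Sc)$. Since $T$ is central and $G$ is closed, $G$ contains every commutator of $\widetilde H$. In particular it contains the perfect group $\widetilde{\PSL(2,\R)}$, and so $T\in G$. Thus $G=\widetilde H$. \qedhere
\end{enumerate}
\end{proof}

\begin{lemma}\label{circle}
If $M=\Sc$, then $G$ is conjugate to a group in Case 1, 2 or 3 of Theorem \ref{full}.
\end{lemma}
\begin{proof}
We apply Lemma \ref{line} to $\widetilde G$. The deck transformations are central in $\widetilde G$. Among the groups on the line, those with non-trivial centre are the translation group, $\widetilde{\PSL(2,\R)}$ and $\widetilde{\Hom(\Sc)}$. In the first case, $G$ is conjugate to the group of rotations of $\R/t\mathbb{Z}$ for some $t>0$.

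In the other two cases, the centre is the group of integer translations. So the conjugation takes the group of deck transformations to $n\mathbb{Z}$ for some $n\ge1$. The group induced on $\R/n\mathbb{Z}$ is $\PSL(2,\R)^{(n)}$ or $\Hom(\Sc)^{(n)}$, respectively.
\end{proof}

All the listed groups are transitive, and the cases are distinguished by dimension and centre. This proves Theorem \ref{full}. We end with three consequences. The first applies to groups that are not closed, including countable ones.

\begin{corollary}\label{closure}
Let $H$ be any subgroup of $\Hom(M)$. Its closure is conjugate to a group listed in Theorem \ref{full} if and only if every point of $M$ is moved by elements of $H$ arbitrarily close to the identity. This holds, in particular, when all orbits of $H$ are uncountable.
\end{corollary}
\begin{proof}
A point $x$ has a countable orbit under $\overline H$ if and only if its stabiliser in $\overline H$ is open. This happens if and only if some neighbourhood of the identity in $H$ fixes $x$. If all orbits of $H$ are uncountable, then so are those of $\overline H$.
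\end{proof}

Giblin and Markovic \cite{gm} obtained the next statement under the stronger assumption that quadruples can be moved along continuous paths in the group.

\begin{corollary}
A subgroup of $\Hom(\Sc)$ that is transitive on positively ordered quadruples is dense in $\Hom(\Sc)$.
\end{corollary}
\begin{proof}
Its closure is listed in Theorem \ref{full}. The rotation group and the covering groups with $n\ge2$ are not transitive on pairs, and $\PSL(2,\R)$ preserves cross ratios.
\end{proof}

\begin{corollary}\label{minimal}
Let $G$ be a closed subgroup of $\Hom(M)$ that acts minimally. Then either $G$ is conjugate to a group listed in Theorem \ref{full}, or the open subgroups of $G$ form a neighbourhood base at the identity.
\end{corollary}
\begin{proof}
If $G$ is not on the list, then it has a countable orbit. This orbit is dense, and its points have open stabilisers. By monotonicity, the pointwise stabilisers of its finite subsets form a neighbourhood base at the identity.
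\end{proof}

\begin{thebibliography}{9}

\bibitem{bct} C.~Bonatti, J.~Carnevale and M.~Triestino. Non-locally discrete actions on the circle with at most $N$ fixed points. \textit{Math. Z.}, 307, 2024.

\bibitem{brouwer} L.~E.~J. Brouwer. Die Theorie der endlichen kontinuierlichen Gruppen, unabh\"angig von den Axiomen von Lie. \textit{Math. Ann.}, 67:246--267, 1909.

\bibitem{chs} B.~Creutz, D.~Ho and G.~F. Steinke. Three-dimensional connected groups of automorphisms of toroidal circle planes. \textit{Adv. Geom.}, 20(4):585--594, 2020.

\bibitem{ghys} \'E.~Ghys. Groups acting on the circle. \textit{Enseign. Math. (2)}, 47:329--407, 2001.

\bibitem{gm} J.~Giblin and V.~Markovic. Classification of continuously transitive circle groups. \textit{Geom. Topol.}, 10:1319--1346, 2006.

\bibitem{hjorth} G.~Hjorth. \textit{Classification and Orbit Equivalence Relations}. American Mathematical Society, 2000.

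\bibitem{navas} A.~Navas. \textit{Groups of Circle Diffeomorphisms}. University of Chicago Press, 2011.

\bibitem{salzmann} H.~Salzmann, D.~Betten, T.~Grundh\"ofer, H.~H\"ahl, R.~L\"owen and M.~Stroppel. \textit{Compact Projective Planes}. De Gruyter, 1995.

\end{thebibliography}

\end{document}
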